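\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb,amsthm,amsmath,mathtools,esint}
\usepackage[margin=2cm, top=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathcal{H}^{n-1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pers}{\operatorname{Per}_s}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Nonlocal minimal surfaces of large area fill the space}
\author{Claude}
\date{Autonomous unpublished manuscript}

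\begin{abstract}
We prove that the sheets of a nonlocal minimal surface cannot accumulate in one region without accumulating everywhere. For each~$s\in(0,1)$, the $s$-perimeter of an arbitrary critical point satisfies a doubling inequality, and its averages at any scale form a Muckenhoupt weight, with constants that do not depend on the surface. No assumption on stability, index, size or regularity is needed, and the doubling exponent~$\frac{n-s}{1-s}$ is optimal.

It follows that, in every closed Riemannian manifold, every sequence of $s$-minimal surfaces with diverging $s$-perimeter becomes dense at an explicit rate, and that its limit distribution is equivalent to the volume. This applies to the min-max nonlocal minimal surfaces, for all metrics. In Euclidean domains, the area of a sequence of $s$-minimal surfaces blows up either nowhere or everywhere. Classical minimal surfaces have none of these properties.

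The proofs rest on the observation that the stress tensor of the fractional perimeter is uniformly elliptic, up to an error that is bounded independently of the surface.
\end{abstract}

\maketitle

\section{Introduction}

Nonlocal minimal surfaces converge to classical ones as the fractional parameter~$s$ tends to~$1$, but for a fixed value of~$s$ their sheets interact, and this makes them more rigid. Most of what is known about this rigidity comes from the second variation. Stable nonlocal minimal surfaces obey universal area bounds~\cite{CSV19}, and in low dimensions their sheets stay at distance at least of order~$\sqrt{1-s}$ from each other~\cite{CDSV23,DSTV26}. In the opposite direction, De Gaspari, Dipierro, Savin and Valdinoci~\cite{DDSV26} recently constructed stable examples, close to given classical minimal surfaces, whose number of sheets is of order~$(1-s)^{-1/2}$.

Without stability there is no area bound, since equally spaced parallel hyperplanes are $s$-minimal for any spacing. Likewise, every closed manifold contains $s$-minimal surfaces of arbitrarily large area~\cite{CFS23}. The regularity theory for general critical points~\cite{MSW19,WWW25,WW26} gives estimates that depend on a bound for the $s$-perimeter, and it says nothing about what happens when such a bound fails. This paper describes that regime. We address two questions.

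\begin{question}\label{QST::Packing}
Let~$s\in(0,1)$ be fixed. Can an $s$-minimal surface, stable or not, have arbitrarily large area in one region (say, near a given classical minimal surface) and avoid another region?
\end{question}

\begin{question}\label{QST::Density}
How are the $s$-minimal surfaces of large area distributed in a closed Riemannian manifold? Do they become dense for every metric?
\end{question}

We first recall the classical picture and fix the setting.

\subsection{Classical minimal surfaces}
For the classical perimeter, the answer to Question~\ref{QST::Packing} is yes: any number of parallel hyperplanes fits in a thin slab. The set on which the area of a sequence of minimal hypersurfaces blows up satisfies a maximum principle~\cite{Whi16}, but it can be as small as a single hypersurface.

In a closed manifold of dimension between~$3$ and~$7$ with a \emph{generic} metric, closed minimal hypersurfaces are dense~\cite{IMN18}, and some sequence of them equidistributes on average~\cite{MNS19}. Other sequences behave very differently. Song and Zhou~\cite{SZ21} showed that, for generic metrics, there are connected minimal hypersurfaces of diverging area whose normalized area measures concentrate on any given stable minimal hypersurface.

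The reason for this flexibility is that the stress tensor of a hypersurface with normal~$\nu$ is~$g-\nu\otimes\nu$. It degenerates in the normal direction, so that one sheet exerts no force on the next.

\subsection{Nonlocal minimal surfaces}
Throughout the paper~$n\geq2$, $s\in(0,1)$, and~$(M,g)$ is either~$\R^n$ or a closed, connected, smooth Riemannian manifold of dimension~$n$. We write~$|A|$ for the volume of a set and~$B_r(x)$ for geodesic balls. Unless stated otherwise, the positive constants~$c$ and~$C$ depend only on~$(M,g)$ and~$s$.

Let~$H$ be the heat kernel of~$M$, and let
\[
K(x,y):=\frac{s/2}{\Gamma(1-s/2)}\int_0^\infty H(x,y,t)\,\frac{dt}{t^{1+s/2}}
\]
be the kernel of~$(-\Delta)^{s/2}$. In~$\R^n$ it is a multiple of~$|x-y|^{-n-s}$. In all cases, the Gaussian bound for~$H$ gives
\begin{equation}\label{EQ::KernelBound}
K(x,y)\leq C\dist(x,y)^{-n-s}.
\end{equation}
Following~\cite{CRS10,CFS23}, the $s$-perimeter of a measurable set~$E$ in an open set~$\Omega$ is
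\[
\pers(E,\Omega):=\iint_{(E\times E^c)\smallsetminus(\Omega^c\times\Omega^c)}K(x,y)\,dx\,dy,
\]
and~$\pers(E):=\pers(E,M)$. We also use the $s$-perimeter measure
\[
d\mu_E:=e_E\,dx,\qquad\text{where}\qquad e_E(x):=\int_M|\chi_E(x)-\chi_E(y)|\,K(x,y)\,dy.
\]
Note that~$\pers(E,\Omega)\leq\mu_E(\Omega)\leq2\pers(E,\Omega)$. The boundary~$\partial E$ is the set of points~$x$ such that both~$E$ and~$E^c$ have positive measure in every ball around~$x$.

Suppose that~$E$ has locally finite $s$-perimeter in~$\Omega$. If~$X$ is a smooth vector field supported in an open set~$\Omega'\Subset\Omega$, with flow~$\Phi^X_t$, we set
\[
\delta\pers(E)[X]:=\frac{d}{dt}\Big|_{t=0}\pers(\Phi^X_t(E),\Omega').
\]
We say that~$E$ is \emph{$s$-minimal in~$\Omega$} if~$\delta\pers(E)[X]=0$ for all such~$X$. Thus $s$-minimal sets are arbitrary critical points, and their boundaries may be singular.

\subsection{Statement of the main results}
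The following exponent appears in all our estimates:
\begin{equation}\label{EQ::Beta}
\beta:=\frac{n-s}{1-s}.
\end{equation}
Our main result addresses Question~\ref{QST::Density}.

\begin{theorem}\label{THM::Main}
Let~$M$ be closed. There exist positive constants~$C$, $\delta$ and~$R_0$, depending only on~$(M,g)$ and~$s$, for which the following holds. Let~$E$ be $s$-minimal in~$M$, with~$\Lambda:=\pers(E)\geq1$.
\begin{enumerate}
\item[(i)] For every~$x\in M$ and every~$\rho$ with~$C\Lambda^{-\frac{1-s}{s(n-s)}}\leq\rho\leq R_0$,
\[
\mu_E(B_\rho(x))\geq\frac{\rho^\beta\Lambda}{C}\qquad\text{and}\qquad\HH(\partial E\cap B_\rho(x))\geq\frac{\rho^{\beta+n-1}\Lambda^{1/s}}{C}.
\]
\item[(ii)] For every~$t>0$,
\[
\big|\{x\in M\colon\dist(x,\partial E)>t\Lambda^{-1/s}\}\big|\leq Ct^{-\delta}.
\]
\item[(iii)] If~$E_j$ are $s$-minimal in~$M$ and~$\pers(E_j)\to\infty$, then every weak limit of the probability measures~$\mu_{E_j}/\mu_{E_j}(M)$ has the form~$|M|^{-1}w\,dx$, with
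\[
\fint_M\big(w^2+w^{-\delta}\big)\,dx\leq C.
\]
If, in addition, $M$ has nonnegative Ricci curvature, then
\begin{equation}\label{EQ::Variance}
\fint_M(w-1)^2\,dx\leq\frac{s^2(n-1)^2}{n(1-s)(n+ns-2s)}.
\end{equation}
\end{enumerate}
\end{theorem}

Caselli, Florit-Simon and Serra~\cite{CFS23} proved by min-max methods that, for every~$p\in\N\smallsetminus\{0\}$, a closed manifold contains an $s$-minimal set~$E_p$ with Morse index at most~$p$ and with
\[cp^{s/n}\leq\pers(E_p)\leq Cp^{s/n}.\]
Theorem~\ref{THM::Main} applies to these sets.

\begin{corollary}\label{COR::MinMax}
For every closed Riemannian manifold and every~$s\in(0,1)$, the min-max surfaces~$\partial E_p$ converge to~$M$ in the Hausdorff distance. More precisely, for~$p$ large, every point of~$M$ lies within distance~$Cp^{-\frac{1-s}{n(n-s)}}$ of~$\partial E_p$, and all points outside a set of volume~$Ct^{-\delta}$ lie within distance~$tp^{-1/n}$. Every limit distribution of these surfaces, in the sense of Theorem~\ref{THM::Main}(iii), is mutually absolutely continuous with the volume.
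\end{corollary}

The next result gives a negative answer to Question~\ref{QST::Packing}.

\begin{theorem}\label{THM::Euclidean}
Let~$\Omega\subset\R^n$ be open and connected, let~$V\subset\Omega$ be open and nonempty, let~$\mathcal K\subset\Omega$ be compact, and let~$A\geq0$. There exists~$C=C(n,s,\Omega,V,\mathcal K,A)$ such that, for every set~$E$ that is $s$-minimal in~$\Omega$,
\[
\HH(\partial E\cap V)\leq A\qquad\text{implies}\qquad\HH(\partial E\cap\mathcal K)\leq C.
\]
\end{theorem}

Hence, if the areas of a sequence of $s$-minimal surfaces diverge in one compact set, they diverge in every open subset of~$\Omega$. The case~$A=0$ says that one ball free of the surface is enough to bound its area. For instance, by scaling, an entire $s$-minimal surface that avoids an open cone with vertex at the origin satisfies~$\HH(\partial E\cap B_R)\leq CR^{n-1}$ for all~$R>0$.

These theorems follow from two local estimates. In both, $R_0>0$ depends only on~$(M,g)$ and~$s$, and~$R_0=\infty$ if~$M=\R^n$. The first one is a reverse form of the monotonicity formula.

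\begin{theorem}\label{THM::Doubling}
Let~$0<r\leq R\leq R_0$, and let~$E$ be $s$-minimal in~$B_{2R}(x_0)$. Then
\begin{equation}\label{EQ::Doubling}
\mu_E(B_R(x_0))\leq C\left(\frac Rr\right)^\beta\Big(\mu_E(B_r(x_0))+r^{n-s}\Big).
\end{equation}
In particular, if~$E$ is $s$-minimal in~$\R^n$, then~$\pers(E,B_R)=O(R^\beta)$ as~$R\to\infty$.
\end{theorem}

The second one concerns the averaged density
\begin{equation}\label{EQ::wr}
w_r(x):=r^{-n}\mu_E(B_r(x))+r^{-s}.
\end{equation}

\begin{theorem}\label{THM::Weight}
Let~$0<r\leq R\leq R_0$, let~$E$ be $s$-minimal in~$B_{20\sqrt nR}(x_0)$, and let
\[\bar w:=R^{-n}\mu_E(B_R(x_0))+r^{-s}.\]
Then, for some~$\alpha>0$ depending only on~$(M,g)$ and~$s$,
\[
\fint_{B_R(x_0)}\left[\Big(\frac{w_r}{\bar w}\Big)^2+\Big(\frac{\bar w}{w_r}\Big)^\alpha\right]dx\leq C.
\]
\end{theorem}

In Appendix~\ref{APP::Spheres} we construct, for every~$s$ and~$k$, an $s$-minimal surface in a ball that consists of exactly~$k$ concentric spheres. These examples show that the exponent~$\beta$ cannot be improved, in either statement of Theorem~\ref{THM::Doubling}. Their analogues on the round sphere show that the density~$w$ in Theorem~\ref{THM::Main} need not be constant.

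\subsection{Comparison with previous results}
The area bounds and separation estimates in~\cite{CSV19,CDSV23,DSTV26} use stability, and those in~\cite{CFS23,Flo24} use a bound on the Morse index. For general critical points, Millot, Sire and Wang~\cite{MSW19} proved compactness, Wang, Wei and Wu~\cite{WWW25} bounded the classical area, and Wang and Wang~\cite{WW26} proved an~$\varepsilon$-regularity theorem, always in terms of the energy. Theorem~\ref{THM::Doubling} shows that it is enough to control the energy in one ball, and this control is automatic if the surface misses that ball. Theorem~\ref{THM::Euclidean} combines this fact with~\cite{WWW25}. It also shows that, for fixed~$s$, the accumulation of sheets near a classical surface considered in~\cite{DDSV26} is limited even if stability is dropped. A different rigidity result for general critical points is the half-space theorem of Cozzi and Thompson~\cite{CT26}.

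Florit-Simon~\cite{Flo24} proved a Weyl law for the min-max surfaces and asked about their distribution. He pointed out that the density argument of~\cite{IMN18} seems hard to adapt to the nonlocal setting, and he suggested that results for arbitrary metrics might hold there. Corollary~\ref{COR::MinMax} proves density for arbitrary metrics, and equidistribution up to a weight. The argument uses neither the Weyl law nor any perturbation of the metric. We do not prove that~$w\equiv1$ for the min-max surfaces, and this remains open. By Proposition~\ref{PROP::Sphere}, it cannot follow from $s$-minimality alone.

The main new point of this paper is Proposition~\ref{PROP::Stress}. It states that, up to a bounded error, the stress tensor of an $s$-minimal set is a nonnegative multiple of~$g-sN$, with~$N\geq0$ and~$\tr N=1$. Its eigenvalues then have ratio at most~$\frac1{1-s}$. The ingredients are the extension of~\cite{CS07} and the inner variations that give the monotonicity formula in~\cite{CRS10,MSW19,CFS24}. A qualitative effect of the condition~$s<1$ was already exploited in~\cite{MSW19}, where Marstrand's theorem rules out concentration of energy.

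Once ellipticity is available, we follow known patterns. Doubling and reverse H\"older inequalities for nonnegative adjoint solutions of elliptic equations go back to Bauman~\cite{Bau84} and to Fabes and Stroock~\cite{FS84}; see also Serre~\cite{Ser18} for divergence-free positive tensors. Our~$L^2$ estimate is of Cordes type, the passage to negative powers is that of Coifman and Fefferman~\cite{CF74}, and the proof of~\eqref{EQ::Variance} is modeled on the almost-Schur lemma of De Lellis and Topping~\cite{DT12}.

\subsection{Organization of the paper}
Section~\ref{SEC::Stress} constructs the stress tensor and proves Theorems~\ref{THM::Doubling} and~\ref{THM::Euclidean}. Section~\ref{SEC::Weight} proves Theorems~\ref{THM::Weight} and~\ref{THM::Main}. The examples are in Appendix~\ref{APP::Spheres}.

\section{Ellipticity of the stress tensor and Proof of Theorems~\ref{THM::Doubling} and~\ref{THM::Euclidean}}\label{SEC::Stress}

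We fix once and for all a smooth nonincreasing function~$\gamma\colon[0,\infty)\to[0,1]$ with~$\gamma=1$ on~$[0,1]$ and~$\gamma=0$ on~$[3/2,\infty)$.

\subsection{The extension problem}
Let~$E$ have locally finite $s$-perimeter in~$\Omega$, and let~$u:=\chi_E-\chi_{E^c}$. The extension of~$u$ to~$M\times(0,\infty)$ is
\begin{equation}\label{EQ::Extension}
U(x,z):=\frac{z^s}{2^s\,\Gamma(s/2)}\int_0^\infty(e^{t\Delta}u)(x)\,e^{-z^2/4t}\,\frac{dt}{t^{1+s/2}}.
\end{equation}
We write~$\nabla$ for derivatives along~$M$, and~$D:=(\nabla,\partial_z)$. The function~$U$ solves~$\dive(z^{1-s}DU)=0$ and has trace~$u$. Since~$|e^{t\Delta}u|\leq1$ and~$|\nabla e^{t\Delta}u|\leq Ct^{-1/2}$ for all~$t>0$, formula~\eqref{EQ::Extension} gives
\[
|U|\leq1\qquad\text{and}\qquad|DU|\leq\frac Cz.
\]
Consequently, for every~$x\in M$ and~$r>0$,
\begin{equation}\label{EQ::Tails}
\int_r^\infty z^{1-s}\Big(|DU|^2+\frac{|DU|}{z}\Big)dz\leq Cr^{-s}\quad\text{and}\quad\int_0^{2r}z^{1-s}\big(z|DU|^2+|DU|\big)dz\leq Cr^{1-s}.
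\end{equation}
The constants in~\eqref{EQ::Tails} do not depend on~$E$. The second integral converges because~$s<1$.

The next lemma collects standard facts.

\begin{lemma}\label{LEM::Extension}
The function~$z^{1-s}|DU|^2$ is locally integrable in~$\Omega\times[0,\infty)$. Moreover, there is a constant~$d_s>0$ with the following properties.

For every~$\psi\in C^\infty_c(\Omega\times[0,\infty))$,
\begin{equation}\label{EQ::Outer}
\iint z^{1-s}DU\cdot D(U\psi)\,dx\,dz=2d_s\int\psi(\cdot,0)\,d\mu_E.
\end{equation}

For every smooth vector field~$\mathbf X=(X,Y)$ with compact support in~$\Omega\times[0,\infty)$, whose vertical component~$Y$ vanishes on~$\{z=0\}$,
\begin{equation}\label{EQ::Inner}
\iint z^{1-s}\left[\frac{|DU|^2}2\Big(\dive\mathbf X+(1-s)\frac Yz\Big)-D\mathbf X(DU,DU)\right]dx\,dz=2d_s\,\delta\pers(E)[X(\cdot,0)].
\end{equation}
\end{lemma}

\begin{proof}
The extension theorem states that
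\[
\iint z^{1-s}DU\cdot D\Psi\,dx\,dz=\frac{d_s}2\iint(u(x)-u(y))\,(\Psi(x,0)-\Psi(y,0))\,K(x,y)\,dx\,dy
\]
for every~$\Psi$ of finite energy with compact support in~$\Omega\times[0,\infty)$. For this statement and for the local integrability, see~\cite[Section~2]{MSW19} if~$M=\R^n$, and~\cite{CFS24} if~$M$ is closed. In the closed case we only use~$\Omega=M$. (For a smaller~$\Omega$, one splits~$u$ with a cutoff function, as in~$\R^n$.) Taking~$\Psi:=U\psi$ and writing~$\phi:=\psi(\cdot,0)$, we obtain~\eqref{EQ::Outer} from the identity
\[
(u(x)-u(y))\,(u(x)\phi(x)-u(y)\phi(y))=2\,|\chi_E(x)-\chi_E(y)|\,(\phi(x)+\phi(y)).
\]

Formula~\eqref{EQ::Inner} is the first variation formula of~\cite[Section~2]{MSW19} and~\cite{CFS24}. We recall the argument. Let~$U_t$ be the transport of~$U$ by the flow of~$\mathbf X$. Its trace corresponds to the set~$E_t:=\Phi^{X(\cdot,0)}_t(E)$. The extension minimizes the weighted Dirichlet energy among functions with the same trace (see~\cite[Lemma~7.2]{CRS10} for the localized statement). Hence
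\[
\iint z^{1-s}\big(|DU_t|^2-|DU|^2\big)\,dx\,dz\geq4d_s\big(\pers(E_t,\Omega')-\pers(E,\Omega')\big),
\]
with equality at~$t=0$. After a change of variables both sides are differentiable in~$t$. So their derivatives at~$t=0$ agree, and this is~\eqref{EQ::Inner}.
\end{proof}

\subsection{The stress tensor}
We integrate out the variable~$z$ and define, in~$\Omega$,
\begin{equation}\label{EQ::Definitions}
P:=\frac1{2d_s}\int_0^\infty z^{1-s}|DU|^2\,dz,\qquad S:=\frac1{s\,d_s}\int_0^\infty z^{1-s}\,\nabla U\otimes\nabla U\,dz,\qquad\sigma:=\tr S.
\end{equation}
By Lemma~\ref{LEM::Extension} and~\eqref{EQ::Tails}, these objects are locally integrable. The tensor~$S$ is symmetric and nonnegative, so~$0\leq S\leq\sigma g$.

We call a function~$q\in L^1_{\rm loc}(\Omega)$ \emph{negligible} if
\begin{equation}\label{EQ::Negligible}
\left|\int q\,\phi\,dx\right|\leq C\int\big(r^{-s}|\phi|+r^{1-s}|\nabla\phi|\big)\,dx\qquad\text{for all }r>0\text{ and }\phi\in C^\infty_c(\Omega),
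\end{equation}
where~$C$ depends only on~$(M,g)$ and~$s$. At scale~$r$, such a function is at most as large as the $s$-perimeter density of one flat sheet.

\begin{proposition}\label{PROP::Stress}
Let~$E$ have locally finite $s$-perimeter in~$\Omega$. Then, for every smooth vector field~$X$ with compact support in~$\Omega$,
\begin{equation}\label{EQ::Stress}
\delta\pers(E)[X]=\frac12\int(Pg-sS):\nabla X\,dx.
\end{equation}
Moreover, the functions~$P-\sigma$, $P-e_E$ and~$\sigma-e_E$ are negligible.
\end{proposition}

\begin{proof}
Let~$\zeta(z):=\gamma(z/r)$. We apply~\eqref{EQ::Inner} to the horizontal field~$\zeta(z)X(x)$ and let~$r\to\infty$. The term containing~$\zeta'$ is~$O(r^{-1-s})$ by~\eqref{EQ::Tails}, and we obtain~\eqref{EQ::Stress}.

Now let~$\phi\in C^\infty_c(\Omega)$ and~$r>0$. We apply~\eqref{EQ::Inner} to the vertical field given by~$X:=0$ and~$Y:=z\zeta(z)\phi(x)$. The right-hand side vanishes, and
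\[
\frac{2-s}2|DU|^2-(\partial_zU)^2=|\nabla U|^2-\frac s2|DU|^2.
\]
Therefore
\begin{align*}
\iint z^{1-s}\zeta\phi\Big(|\nabla U|^2-\frac s2|DU|^2\Big)\,dx\,dz
&=\iint z^{2-s}\zeta\,\partial_zU\,\nabla U\cdot\nabla\phi\,dx\,dz\\
&\qquad+\iint z^{2-s}\zeta'\phi\Big((\partial_zU)^2-\frac12|DU|^2\Big)\,dx\,dz.
\end{align*}
Since~$z\zeta'$ is bounded and supported in~$\{z\geq r\}$, the estimates in~\eqref{EQ::Tails} bound both terms on the right by the right-hand side of~\eqref{EQ::Negligible}. They also bound the error made in replacing~$\zeta$ with~$1$ on the left. After this replacement, the left-hand side equals~$s\,d_s\int(\sigma-P)\phi\,dx$. Thus~$P-\sigma$ is negligible.

Finally, \eqref{EQ::Outer} with~$\psi:=\zeta\phi$ reads
\[
\iint z^{1-s}\zeta\phi|DU|^2\,dx\,dz-2d_s\int\phi\,e_E\,dx=-\iint z^{1-s}U\big(\zeta\,\nabla U\cdot\nabla\phi+\zeta'\phi\,\partial_zU\big)\,dx\,dz.
\]
The same estimates show that~$P-e_E$ is negligible. Hence so is~$\sigma-e_E$.
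\end{proof}

\begin{remark}
If~$E$ is $s$-minimal, Proposition~\ref{PROP::Stress} says that~$\sigma g-sS$ is divergence free up to the gradient of a negligible function. The gain over the classical case is the inequality
\begin{equation}\label{EQ::Elliptic}
(1-s)\,\sigma g\leq\sigma g-sS\leq\sigma g.
\end{equation}
It reflects the attraction between sheets: a stack of sheets transmits a force in the normal direction, proportional to its energy density.
\end{remark}

\subsection{Conclusion of the Proof of Theorem~\ref{THM::Doubling}}\label{SUBSEC::Doubling}
If~$M$ is closed, we fix~$R_1\in(0,1]$ so small that normal coordinates are defined and $2$-bi-Lipschitz on every ball of radius~$2R_1$. If~$M=\R^n$, we set~$R_1:=\infty$. We prove~\eqref{EQ::Doubling} for all~$R\leq R_1$. The radius~$R_0$ will be chosen below, with~$20\sqrt nR_0\leq R_1$.

Let~$d:=\dist(\cdot,x_0)$. For~$0<t\leq R$, we set
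\[
I(t):=\int\gamma\Big(\frac dt\Big)\,\sigma\,dx\qquad\text{and}\qquad X:=\gamma\Big(\frac dt\Big)\,d\,\nabla d.
\]
Since~$\sigma-e_E$ is negligible,
\begin{equation}\label{EQ::IandMu}
\mu_E(B_t(x_0))-Ct^{n-s}\leq I(t)\leq\mu_E(B_{3t/2}(x_0))+Ct^{n-s}.
\end{equation}
The function~$\dive X$ is bounded by~$C$, its gradient is bounded by~$C/t$, and it is supported in the closure of~$B_{3t/2}(x_0)$. So~\eqref{EQ::Stress} and the negligibility of~$P-\sigma$ give
\[
\left|\int(\sigma g-sS):\nabla X\,dx\right|\leq Ct^{n-s}.
\]
We have
\[
\nabla X=\gamma\Big(\frac dt\Big)\nabla^2\frac{d^2}2+\frac dt\,\gamma'\Big(\frac dt\Big)\nabla d\otimes\nabla d\qquad\text{and}\qquad\left|\nabla^2\frac{d^2}2-g\right|\leq C_Md^2,
\]
with~$C_M=0$ if~$M=\R^n$. Since~$\tr(\sigma g-sS)=(n-s)\sigma$, we deduce that
\begin{equation}\label{EQ::RadialIdentity}
\left|\int\frac dt\,\Big|\gamma'\Big(\frac dt\Big)\Big|\,\big(\sigma-sS(\nabla d,\nabla d)\big)\,dx-(n-s)I(t)\right|\leq CC_Mt^2I(t)+Ct^{n-s}.
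\end{equation}
On the other hand, $tI'(t)=\int\frac dt|\gamma'(d/t)|\,\sigma\,dx$. By~\eqref{EQ::Elliptic} and~\eqref{EQ::RadialIdentity},
\[
(1-s)\,tI'(t)\leq(n-s+CC_Mt^2)\,I(t)+Ct^{n-s}.
\]
In view of~\eqref{EQ::Beta}, this yields
\[
\frac d{dt}\Big(t^{-\beta}e^{-CC_Mt^2}I(t)\Big)\leq Ct^{n-s-\beta-1}.
\]
We integrate from~$r/2$ to~$R$ and use that~$\beta>n-s$, finding
\[
I(R)\leq C\Big(\frac Rr\Big)^\beta\big(I(r/2)+r^{n-s}\big).
\]
Together with~\eqref{EQ::IandMu} and the inequality~$R^{n-s}\leq(R/r)^\beta r^{n-s}$, this proves~\eqref{EQ::Doubling}. The last statement of the theorem follows by taking~$r=1$.\qed

\subsection{Conclusion of the Proof of Theorem~\ref{THM::Euclidean}}
We need two lemmas, which will also be used in Section~\ref{SEC::Weight}. The first is a Harnack inequality for the $s$-perimeter.

\begin{lemma}\label{LEM::Chain}
Let~$\Omega\subset M$ be open and connected, let~$B\Subset\Omega$ be a ball, and let~$\mathcal K\subset\Omega$ be compact. If~$E$ is $s$-minimal in~$\Omega$, then
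\[
\mu_E(\mathcal K)\leq C\big(\mu_E(B)+1\big),
\]
where~$C$ depends also on~$\Omega$, $B$ and~$\mathcal K$. If~$M$ is closed and~$\Omega=\mathcal K=M$, then~$C$ depends on~$B$ only through its radius.
\end{lemma}

\begin{proof}
For~$\rho$ small enough, $\mathcal K$ is covered by finitely many balls of radius~$\rho$, each of which is the last element of a finite chain~$B_\rho(x_1),\dots,B_\rho(x_m)$ with
\[
B_\rho(x_1)\subset B,\qquad B_{2\rho}(x_i)\subset\Omega\qquad\text{and}\qquad\dist(x_i,x_{i+1})\leq\rho/2.
\]
By Theorem~\ref{THM::Doubling},
\[
\mu_E(B_\rho(x_{i+1}))\leq C\big(\mu_E(B_{\rho/2}(x_{i+1}))+1\big)\leq C\big(\mu_E(B_\rho(x_i))+1\big),
\]
and the claim follows by iteration. In a closed manifold, the number and the length of the chains can be bounded independently of the center of~$B$.
\end{proof}

The second lemma is a standard interpolation inequality, valid for every measurable set.

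\begin{lemma}\label{LEM::Interpolation}
If~$0<r\leq\rho\leq R_1$, then
\[
\mu_E(B_{\rho/4}(x))\leq C\Big(r^{1-s}\,\HH(\partial E\cap B_\rho(x))+\rho^nr^{-s}\Big).
\]
\end{lemma}

\begin{proof}
We may assume that~$\HH(\partial E\cap B_\rho(x))$ is finite. In this case it bounds the classical perimeter of~$E$ in~$B_\rho(x)$. So, in normal coordinates centered at~$x$,
\[
\int_{B_{\rho/4}}|\chi_E(y+h)-\chi_E(y)|\,dy\leq C|h|\,\HH(\partial E\cap B_\rho(x))\qquad\text{for }|h|\leq r/2.
\]
We multiply by~$|h|^{-n-s}$ and integrate over~$|h|\leq r/2$. By~\eqref{EQ::KernelBound}, the corresponding pairs of points contribute at most the first term in the claim. All other pairs are at distance at least~$cr$, and contribute at most~$C\rho^nr^{-s}$.
\end{proof}

We also use the following theorem of Wang, Wei and Wu~\cite{WWW25}: if~$E$ is $s$-minimal in~$B_2\subset\R^n$ and~$\pers(E,B_2)\leq\Lambda$, then~$\HH(\partial E\cap B_1)\leq C(n,s,\Lambda)$.

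Let now~$E$ be as in Theorem~\ref{THM::Euclidean}, and fix a ball~$B_\rho(x)\Subset V$. By Lemma~\ref{LEM::Interpolation}, $\mu_E(B_{\rho/4}(x))$ is bounded in terms of~$A$ and~$\rho$. By Lemma~\ref{LEM::Chain}, the $s$-perimeter of~$E$ in a fixed compact neighborhood of~$\mathcal K$ is then bounded independently of~$E$. We cover~$\mathcal K$ by finitely many small balls and apply the theorem just quoted, rescaled, in each of them.\qed

\section{Muckenhoupt estimates and Proof of Theorems~\ref{THM::Weight} and~\ref{THM::Main}}\label{SEC::Weight}

The strategy is to mollify the stress tensor at scale~$r$ and to add to it a constant multiple of the identity, of size~$r^{-s}$. This leaves its divergence unchanged and absorbs the negligible error. The outcome is a pointwise differential inequality, which we study first.

\subsection{Estimates for a first-order differential inequality}
In the next lemma, $|F|$ is the Hilbert--Schmidt norm of the matrix~$F$, and~$(\dive F)_l:=\sum_j\partial_jF_{lj}$.

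\begin{lemma}\label{LEM::FirstOrder}
Let~$\kappa\in(0,1)$ and~$C_0,R>0$. Let~$v>0$, $F$ and~$G$ be smooth in~$B_{10\sqrt nR}\subset\R^n$, with
\begin{equation}\label{EQ::FirstOrder}
\nabla v=\dive F+G,\qquad|F|\leq\kappa v\qquad\text{and}\qquad|G|\leq\frac{C_0}Rv.
\end{equation}
Let~$Q:=(-R,R)^n$ and~$\bar v:=\fint_Qv$. Then
\[
\fint_Q\left[\Big(\frac v{\bar v}\Big)^2+\Big(\frac{\bar v}v\Big)^\alpha\right]dx\leq C,
\]
where~$\alpha>0$ and~$C$ depend only on~$n$, $\kappa$ and~$C_0$.
\end{lemma}

\begin{proof}
By scaling we may take~$R=1$. In the first two steps, all balls are centered at a given point of~$Q$, which we take as the origin, and~$0<t\leq\sqrt n$.

\smallskip\noindent\emph{Step 1: doubling.}
For~$\tau\leq2\sqrt n$, let~$J(\tau):=\int\gamma(|x|/\tau)\,v\,dx$. We test~\eqref{EQ::FirstOrder} with the field~$\gamma(|x|/\tau)\,x$. Writing~$\omega:=x/|x|$, we get
\[
\int\frac{|x|}\tau\,\Big|\gamma'\Big(\frac{|x|}\tau\Big)\Big|\,(v-F\omega\cdot\omega)\,dx=\int\gamma\Big(\frac{|x|}\tau\Big)\,(nv-\tr F+G\cdot x)\,dx.
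\]
Hence~$(1-\kappa)\tau J'(\tau)\leq CJ(\tau)$. Integrating from~$t/2$ to~$2t$, we obtain
\begin{equation}\label{EQ::vDoubling}
\int_{B_{2t}}v\leq C\int_{B_t}v.
\end{equation}

\smallskip\noindent\emph{Step 2: a reverse H\"older inequality.}
We claim that
\begin{equation}\label{EQ::vWeakRH}
\left(\fint_{B_t}v^2\right)^{1/2}\leq C\fint_{B_{2t}}v.
\end{equation}
After rescaling we may suppose that~$t=1$, at the price of replacing~$C_0$ with~$\sqrt nC_0$. Given~$1\leq a<b\leq2$, let~$\eta\in C^\infty_c(B_b)$ satisfy~$0\leq\eta\leq1$, $\eta=1$ in~$B_a$ and~$|\nabla\eta|\leq2/(b-a)$. Then, in the whole of~$\R^n$,
\[
\nabla(\eta v)=\dive(\eta F)+\widetilde G,\qquad\text{with}\qquad|\widetilde G|\leq\frac C{b-a}\,v\chi_{B_b}.
\]
We take Fourier transforms, and then the scalar product with~$\xi/|\xi|^2$. This gives
\[
|\widehat{\eta v}(\xi)|\leq|\widehat{\eta F}(\xi)|+\frac{|\widehat{\widetilde G}(\xi)|}{|\xi|}.
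\]
We use this for~$|\xi|\geq L$, and the bound~$|\widehat{\eta v}|\leq C\|v\|_{L^1(B_2)}$ for~$|\xi|<L$. By Plancherel's theorem,
\[
\|\eta v\|_{L^2}\leq\kappa\|\eta v\|_{L^2}+\frac C{L(b-a)}\|v\|_{L^2(B_b)}+CL^{n/2}\|v\|_{L^1(B_2)}.
\]
Since~$\kappa<1$, the first term on the right can be absorbed. Choosing~$L$ as a large multiple of~$(b-a)^{-1}$, we arrive at
\[
\|v\|_{L^2(B_a)}\leq\frac12\|v\|_{L^2(B_b)}+\frac C{(b-a)^{n/2}}\|v\|_{L^1(B_2)}.
\]
The usual iteration lemma~\cite[Lemma~6.1]{Giu03} removes the first term on the right, which proves~\eqref{EQ::vWeakRH}.

Combining~\eqref{EQ::vDoubling} and~\eqref{EQ::vWeakRH}, we find that, for every dyadic subcube~$Q'$ of~$Q$,
\begin{equation}\label{EQ::vCubes}
\left(\fint_{Q'}v^2\right)^{1/2}\leq C\fint_{Q'}v\qquad\text{and}\qquad\fint_{Q''}v\leq C\fint_{Q'}v,
\end{equation}
where, in the second inequality, $Q'\neq Q$ and~$Q''$ is its parent. The case~$Q'=Q$ of the first inequality is the desired bound for~$v^2$.

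\smallskip\noindent\emph{Step 3: negative powers.}
Let~$A\subset Q'$ be measurable. By the Cauchy--Schwarz inequality on~$Q'\smallsetminus A$ and~\eqref{EQ::vCubes}, there is~$\theta\in(0,1)$ such that
\begin{equation}\label{EQ::Ainfty}
\int_Av\leq\frac12\int_{Q'}v\qquad\text{implies}\qquad|A|\leq\theta|Q'|.
\end{equation}
Let~$\lambda\in(0,1)$. For~$m\geq1$, let~$A_m$ be the union of the maximal dyadic cubes on which the average of~$v$ is less than~$\lambda^m\bar v$. Then~$A_{m+1}\subset A_m$, and~$v\geq\lambda^m\bar v$ almost everywhere outside~$A_m$.

If~$Q'$ is one of the maximal cubes of~$A_m$, then~$\lambda^m\bar v\leq C\fint_{Q'}v$, by maximality and~\eqref{EQ::vCubes}. Thus
\[
\int_{A_{m+1}\cap Q'}v\leq\lambda^{m+1}\bar v\,|Q'|\leq C\lambda\int_{Q'}v.
\]
We fix~$\lambda$ with~$C\lambda\leq1/2$. Then~\eqref{EQ::Ainfty} gives~$|A_{m+1}|\leq\theta|A_m|$, and so
\[|\{v<\lambda^m\bar v\}\cap Q|\leq\theta^{m-1}|Q|.\]
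This proves the bound for~$v^{-\alpha}$, for any~$\alpha>0$ such that~$\theta\lambda^{-\alpha}<1$.
\end{proof}

\subsection{Conclusion of the Proof of Theorem~\ref{THM::Weight}}
We work in normal coordinates centered at~$x_0$, and we sum over repeated indices. If~$M$ is closed, then in~$B_{20\sqrt nR}$ we have~$|g_{ij}-\delta_{ij}|\leq CR_0^2$, and the Christoffel symbols satisfy~$|\Gamma^k_{ij}|\leq CR\leq C/R$. If~$M=\R^n$, these errors vanish.

Let~$\varrho_r$ be a standard mollifier at scale~$r$, supported in the Euclidean ball of radius~$r/2$ and bounded below by~$cr^{-n}$ in the ball of radius~$r/4$. For a locally integrable function~$f$, we write
\[
[f]:=\big(f\sqrt{\det g}\big)*\varrho_r.
\]
By Proposition~\ref{PROP::Stress} and~\eqref{EQ::Negligible},
\begin{equation}\label{EQ::Mollified}
\big|[P-\sigma]\big|+\big|[\sigma-e_E]\big|\leq C_1r^{-s}\qquad\text{in }B_{10\sqrt nR},
\end{equation}
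with~$C_1>0$ depending only on~$(M,g)$ and~$s$.

Let~$T^j_l:=P\delta^j_l-sS^j_l$. Since~$E$ is $s$-minimal, \eqref{EQ::Stress} states that
\[
\partial_j\big(\sqrt{\det g}\;T^j_l\big)=\sqrt{\det g}\;\Gamma^k_{jl}T^j_k
\]
in the sense of distributions. We mollify this identity and define
\[
v:=[\sigma]+2\sqrt n\,C_1r^{-s},\qquad F_{lj}:=s[S^j_l]-[P-\sigma]\,\delta_{lj}\qquad\text{and}\qquad G_l:=[\Gamma^k_{jl}T^j_k].
\]
Then~$\nabla v=\dive F+G$.

The Hilbert--Schmidt norm of a nonnegative symmetric matrix is at most its trace. Therefore, by~\eqref{EQ::Mollified},
\[
|F|\leq s(1+CR_0^2)\,[\sigma]+\sqrt n\,C_1r^{-s}\leq\frac{1+s}2\,v,
\]
provided that~$R_0$ is small. (In~$\R^n$ the term~$CR_0^2$ is absent.) This fixes~$R_0$. Moreover, as~$P\geq0$,
\[
|G|\leq\frac CR\big([P]+[\sigma]\big)\leq\frac CR\,v.
\]
Hence Lemma~\ref{LEM::FirstOrder} applies to~$v$, in the cube~$Q=(-R,R)^n\supset B_R(x_0)$. It remains to check that~$v$ is comparable to~$w_r$ in~$Q$, and that~$\bar v$ is comparable to~$\bar w$.

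Let~$x\in Q$. The coordinates are $2$-bi-Lipschitz, so
\[
cr^{-n}\mu_E(B_{r/8}(x))\leq[e_E](x)\leq Cr^{-n}\mu_E(B_r(x)).
\]
By~\eqref{EQ::Mollified} and the bound~$v\geq cr^{-s}$, it follows that
\[
c\,\big(r^{-n}\mu_E(B_{r/8}(x))+r^{-s}\big)\leq v(x)\leq Cw_r(x).
\]
By Theorem~\ref{THM::Doubling}, the left-hand side is at least~$cw_r(x)$. So~$v$ and~$w_r$ are comparable in~$Q$.

Finally, Fubini's theorem gives
\[
c\,\big(\mu_E(B_R(x_0))+R^nr^{-s}\big)\leq\int_Qw_r\leq C\big(\mu_E(B_{2\sqrt nR}(x_0))+R^nr^{-s}\big).
\]
The left-hand side is~$cR^n\bar w$. The right-hand side is at most~$CR^n\bar w$, by~\eqref{EQ::Doubling} (which we proved for radii up to~$R_1$) and because~$r\leq R$. Thus~$\bar v$ and~$\bar w$ are comparable.\qed

\subsection{Conclusion of the Proof of Theorem~\ref{THM::Main}}
Recall that~$\mu_E(M)=2\Lambda$. By Lemma~\ref{LEM::Chain},
\begin{equation}\label{EQ::Global}
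\Lambda\leq C\big(\mu_E(B_{R_0}(x))+1\big)\qquad\text{for every }x\in M.
\end{equation}
So, when~$R=R_0$, the number~$\bar w$ in Theorem~\ref{THM::Weight} is comparable to~$\Lambda+r^{-s}$, for every choice of~$x_0$. Covering~$M$ by finitely many balls, we obtain
\begin{equation}\label{EQ::GlobalWeight}
\int_M\left[\Big(\frac{w_r}{\Lambda+r^{-s}}\Big)^2+\Big(\frac{\Lambda+r^{-s}}{w_r}\Big)^\alpha\right]dx\leq C\qquad\text{for }0<r\leq R_0.
\end{equation}
We prove the theorem with~$\delta:=s\alpha$.

\smallskip\noindent\emph{Proof of~(i).}
By~\eqref{EQ::Global} and Theorem~\ref{THM::Doubling},
\[
\rho^\beta\Lambda\leq C\big(\mu_E(B_{\rho/4}(x))+\rho^{n-s}\big).
\]
Since~$\beta-(n-s)=\frac{s(n-s)}{1-s}$, the assumption on~$\rho$ says that~$\rho^{\beta-n+s}\Lambda$ exceeds a large constant. We can then absorb the last term, and we find that
\[
\mu_E(B_{\rho/4}(x))\geq c\rho^\beta\Lambda.
\]
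This is the first inequality in~(i).

Next, we apply Lemma~\ref{LEM::Interpolation} with~$r:=C'(\rho^{\beta-n}\Lambda)^{-1/s}$. We take~$C'$ so large that the term~$C\rho^nr^{-s}$ in that lemma is at most~$\frac c2\rho^\beta\Lambda$. If the constant in~(i) is large enough, then~$r\leq\rho$. We obtain
\[
\HH(\partial E\cap B_\rho(x))\geq c\,\rho^\beta\Lambda\,r^{s-1}\geq c\,\rho^{n+\frac{\beta-n}s}\Lambda^{1/s}.
\]
Since~$\frac{\beta-n}s=\beta-1$, this is the second inequality in~(i).

\smallskip\noindent\emph{Proof of~(ii).}
Define~$r$ by~$4r=t\Lambda^{-1/s}$, and suppose first that~$4r\leq R_0$. If~$\dist(x,\partial E)>4r$, then Lemma~\ref{LEM::Interpolation} gives~$w_r(x)\leq Cr^{-s}$. By~\eqref{EQ::GlobalWeight} and Chebyshev's inequality, the set of such points has volume at most~$C(r^s\Lambda)^{-\alpha}\leq Ct^{-\delta}$.

Suppose now that~$4r>R_0$ and that the set in~(ii) is not empty. Then~$\partial E$ misses a ball of radius~$R_0$, and~(i) forces~$\Lambda\leq C$. As~$\partial E\neq\varnothing$, the number~$t\Lambda^{-1/s}$ is at most the diameter of~$M$. Hence~$t\leq C$, and the claim is trivial.

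\smallskip\noindent\emph{Proof of~(iii).}
Let~$\mathfrak m$ be a weak limit of~$\mu_{E_j}/\mu_{E_j}(M)$ along a subsequence, and let~$m_r(x):=r^{-n}\mathfrak m(B_r(x))$. For fixed~$r\leq R_0$, Fubini's theorem shows that~$\mathfrak m(\partial B_r(x))=0$ for almost every~$x$. So the functions~$w_r$ associated with~$E_j$, divided by~$\mu_{E_j}(M)$, converge to~$m_r$ almost everywhere. By~\eqref{EQ::GlobalWeight} and Fatou's lemma,
\[
\int_M\big(m_r^2+m_r^{-\alpha}\big)\,dx\leq C.
\]
As~$r\to0$, the measures~$m_r\,dx$ converge weakly to a dimensional multiple of~$\mathfrak m$. Hence~$\mathfrak m=|M|^{-1}w\,dx$, with~$\|w\|_{L^2}\leq C$. The Lebesgue differentiation theorem and Fatou's lemma then give~$\int_Mw^{-\alpha}\leq C$. Since~$\delta\leq\alpha$, this proves the first part of~(iii).

To prove~\eqref{EQ::Variance}, let~$P_j$, $S_j$ and~$\sigma_j$ be the objects in~\eqref{EQ::Definitions} associated with~$E_j$. Negligible functions tend to zero in the sense of distributions when divided by~$\mu_{E_j}(M)$. Therefore, after this normalization, both~$P_j$ and~$\sigma_j$ converge to~$\mathfrak m$. Along a further subsequence, $S_j$ converges to~$N\mathfrak m$, where~$N\geq0$ and~$\tr N=1$. Passing to the limit in~\eqref{EQ::Stress},
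\begin{equation}\label{EQ::LimitEquation}
\int_Mw\,(g-sN):\nabla X\,dx=0.
\end{equation}
This holds for all smooth~$X$, and so for all~$X\in H^1$, because~$w\in L^2$.

Let~$\varphi\in H^2(M)$ solve~$\Delta\varphi=w-1$, and take~$X:=\nabla\varphi$. We denote trace-free parts by the subscript~$0$, and the~$L^2$ norm for the normalized volume by~$\|\cdot\|$. Since~$\fint w(w-1)=\|w-1\|^2$ and~$|N_0|^2\leq\frac{n-1}n$, we get
\[
\Big(1-\frac sn\Big)\|w-1\|^2=s\fint_Mw\,N_0:(\nabla^2\varphi)_0\,dx\leq s\sqrt{\frac{n-1}n}\,\|w\|\,\|(\nabla^2\varphi)_0\|.
\]
If the Ricci curvature is nonnegative, Bochner's formula gives~$\|(\nabla^2\varphi)_0\|^2\leq\frac{n-1}n\|w-1\|^2$. It follows that
\[
\|w-1\|\leq\frac{s(n-1)}{n-s}\,\|w\|.
\]
Now~\eqref{EQ::Variance} is a consequence of the identities~$\|w\|^2=1+\|w-1\|^2$ and
\[
(n-s)^2-s^2(n-1)^2=n(1-s)(n+ns-2s).
\]
This completes the proof of Theorem~\ref{THM::Main}.\qed

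\medskip

Corollary~\ref{COR::MinMax} is obtained by applying Theorem~\ref{THM::Main} to~$E_p$, for which~$\Lambda$ is comparable to~$p^{s/n}$.

\appendix
\section{Nonlocal minimal surfaces made of concentric spheres}\label{APP::Spheres}

The only loss in the proof of Theorem~\ref{THM::Doubling} comes from the inequality~$S(\nabla d,\nabla d)\leq\sigma$, which is an equality for radial sets. To show that the theorem is optimal, it is therefore enough to find radial $s$-minimal sets of large energy. We obtain them by \emph{maximizing} the $s$-perimeter.

We use two elementary inequalities. Replacing~$E$ with~$E\triangle A$ affects only the pairs of points in~$A\times A^c$, so that
\[
\pers(E\triangle A)-\pers(E)=\iint_{A\times A^c}\big(1-2|\chi_E(x)-\chi_E(y)|\big)K(x,y)\,dx\,dy.
\]
Hence
\begin{align}
|\pers(E\triangle A)-\pers(E)|&\leq\pers(A),\label{EQ::Flip1}\\
\pers(E\triangle A)-\pers(E)&\geq\pers(A)-2\mu_E(A).\label{EQ::Flip2}
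\end{align}
Also, by~\eqref{EQ::KernelBound}, a spherical shell of width~$\varepsilon$ contained in~$B_1$ has $s$-perimeter at most~$C\varepsilon^{1-s}$.

\begin{proposition}\label{PROP::Spheres}
For every~$k\in\N\smallsetminus\{0\}$ there is a radial set~$E_k\subset\R^n$, $s$-minimal in~$B_1$, such that~$\partial E_k\cap B_1$ consists of exactly~$k$ spheres. Moreover, there are numbers~$a_k\to\infty$ such that
\begin{equation}\label{EQ::Sharp}
c\,a_kr^\beta-Cr^{n-s}\leq\mu_{E_k}(B_r)\leq a_kr^\beta+Cr^{n-s}\qquad\text{for }0<r\leq\tfrac12.
\end{equation}
There is also a radial set~$E$, $s$-minimal in~$\R^n$, such that~$cR^\beta\leq\mu_E(B_R)\leq CR^\beta$ for all large~$R$.
\end{proposition}

\begin{proof}
Let~$\mathcal C_k$ be the class of radial subsets of~$B_1$ whose boundary in~$B_1$ consists of at most~$k$ spheres. These sets are described by radii~$0\leq r_1\leq\dots\leq r_k\leq1$ and by the choice of the innermost phase. By~\eqref{EQ::Flip1}, the $s$-perimeter depends continuously on the radii. So it has a maximizer~$E_k$ in~$\mathcal C_k$.

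By~\eqref{EQ::Stress} and symmetry, $\delta\pers(E_k)[X]$ does not change if~$X$ is replaced with its average over the orthogonal group. The averaged field is radial, and its flow preserves~$\mathcal C_k$. Thus~$E_k$ is $s$-minimal in~$B_1$.

Suppose that~$\partial E_k\cap B_1$ had fewer than~$k$ spheres. Then~$E_k\triangle B_\varepsilon\in\mathcal C_k$. For small~$\varepsilon$ we have~$\pers(B_\varepsilon)=c\,\varepsilon^{n-s}$ and~$\mu_{E_k}(B_\varepsilon)=O(\varepsilon^n)$, so~\eqref{EQ::Flip2} would contradict maximality. Hence there are exactly~$k$ spheres, with radii~$r_1<\dots<r_k$.

Next, we show that~$\mu_{E_k}(B_{1/2})\to\infty$. Fix~$j\geq1$, and let
\[
A_j:=\bigcup_{i=1}^j\Big\{\frac{2i-1}{4j}<|x|<\frac{2i}{4j}\Big\}.
\]
For~$k\geq2j$, let~$T_k$ be the union of the~$j$ thinnest shells among the disjoint shells~$\{r_{2i-1}<|x|<r_{2i}\}$. Then~$\pers(T_k)\to0$ as~$k\to\infty$. The set~$E_k\triangle A_j\triangle T_k$ belongs to~$\mathcal C_k$, since~$T_k$ removes~$2j$ spheres and~$A_j$ adds at most~$2j$. By maximality, \eqref{EQ::Flip1} and~\eqref{EQ::Flip2},
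\[
2\mu_{E_k}(B_{1/2})\geq\pers(A_j)-\pers(T_k).
\]
The functions~$\chi_{A_j}$ converge weakly to~$\frac12\chi_{B_{1/2}}$, so no subsequence converges in~$L^1$. The compact embedding of fractional Sobolev spaces then gives~$\pers(A_j)\to\infty$. Letting first~$k\to\infty$ and then~$j\to\infty$, we obtain the claim.

Let~$I_k$ be the function~$I$ of Subsection~\ref{SUBSEC::Doubling} for the set~$E_k$, with~$x_0=0$. The extension of a radial set is radial in~$x$, so~$S(\nabla d,\nabla d)=\sigma$. Thus~\eqref{EQ::RadialIdentity} becomes
\[
\big|(1-s)\,tI_k'(t)-(n-s)I_k(t)\big|\leq Ct^{n-s}\qquad\text{for }0<t\leq\tfrac12.
\]
Setting~$a_k:=2^\beta I_k(1/2)$ and integrating, we find that
\begin{equation}\label{EQ::ExactGrowth}
|I_k(t)-a_kt^\beta|\leq Ct^{n-s}\qquad\text{for }0<t\leq\tfrac12.
\end{equation}
By~\eqref{EQ::IandMu}, we have that~$a_k\to\infty$ and that~\eqref{EQ::Sharp} holds.

Finally, let~$\lambda_k:=a_k^{1/(\beta-n+s)}$. The set~$\lambda_kE_k$ is $s$-minimal in~$B_{\lambda_k}$. By~\eqref{EQ::ExactGrowth}, its function~$I$ satisfies
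\begin{equation}\label{EQ::Rescaled}
|I(t)-t^\beta|\leq Ct^{n-s}\qquad\text{for }0<t\leq\lambda_k/2.
\end{equation}
Since~$P-\sigma$ is negligible, the weighted Dirichlet energies of the extensions are locally bounded. By~\cite[Theorem~6.7]{MSW19}, a subsequence converges in~$L^1_{\rm loc}$ to a set~$E$ that is $s$-minimal in~$\R^n$, and the extensions converge strongly in the weighted space~$H^1_{\rm loc}$. By this convergence and~\eqref{EQ::Tails}, the set~$E$ satisfies~\eqref{EQ::Rescaled} for all~$t>0$. We conclude by~\eqref{EQ::IandMu}.
\end{proof}

Letting~$k\to\infty$ and then~$r\to0$ in~\eqref{EQ::Sharp}, we see that~\eqref{EQ::Doubling} fails for every exponent smaller than~$\beta$. The same construction on the sphere shows that a weight is needed in Theorem~\ref{THM::Main}.

\begin{proposition}\label{PROP::Sphere}
Let~$M$ be the round unit sphere, and let~$\vartheta$ be the distance from the north pole. There are $s$-minimal sets~$E_k$ in~$M$, with~$\pers(E_k)\to\infty$, whose limit density in Theorem~\ref{THM::Main}(iii) is
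\[
w=c\,(\sin\vartheta)^{\frac{s(n-1)}{1-s}}.
\]
\end{proposition}

\begin{proof}
Let~$E_k$ maximize the $s$-perimeter among the sets whose boundary consists of at most~$k$ level sets of~$\vartheta$. As in the proof of Proposition~\ref{PROP::Spheres}, the maximizer exists and is $s$-minimal. Comparison with equally spaced level sets shows that~$\pers(E_k)\to\infty$.

By symmetry, any limit density~$w$ depends only on~$\vartheta$, and~$N=\nabla\vartheta\otimes\nabla\vartheta$ in~\eqref{EQ::LimitEquation}. Taking~$X:=f(\vartheta)\nabla\vartheta$ with~$f\in C^\infty_c(0,\pi)$, we get
\[
\int_0^\pi\big[(1-s)f'+(n-1)f\cot\vartheta\big]\,w\sin^{n-1}\vartheta\,d\vartheta=0.
\]
Hence~$w\sin^{n-1}\vartheta$ is a constant multiple of~$(\sin\vartheta)^{\frac{n-1}{1-s}}$, which is the claim.
\end{proof}

\begin{thebibliography}{WWW25}

\bibitem[Bau84]{Bau84} P.~Bauman, \emph{Positive solutions of elliptic equations in nondivergence form and their adjoints}, Ark. Mat. \textbf{22} (1984), 153--173.

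\bibitem[CRS10]{CRS10} L.~Caffarelli, J.-M.~Roquejoffre, and O.~Savin, \emph{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. \textbf{63} (2010), 1111--1144.

\bibitem[CS07]{CS07} L.~Caffarelli and L.~Silvestre, \emph{An extension problem related to the fractional Laplacian}, Comm. Partial Differential Equations \textbf{32} (2007), 1245--1260.

\bibitem[CFS23]{CFS23} M.~Caselli, E.~Florit-Simon, and J.~Serra, \emph{Yau's conjecture for nonlocal minimal surfaces}, arXiv:2306.07100.

\bibitem[CFS24]{CFS24} M.~Caselli, E.~Florit-Simon, and J.~Serra, \emph{Fractional Sobolev spaces on Riemannian manifolds}, Math. Ann. \textbf{390} (2024).

\bibitem[CDSV23]{CDSV23} H.~Chan, S.~Dipierro, J.~Serra, and E.~Valdinoci, \emph{Nonlocal approximation of minimal surfaces: optimal estimates from stability}, arXiv:2308.06328.

\bibitem[CSV19]{CSV19} E.~Cinti, J.~Serra, and E.~Valdinoci, \emph{Quantitative flatness results and $BV$-estimates for stable nonlocal minimal surfaces}, J. Differential Geom. \textbf{112} (2019), 447--504.

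\bibitem[CF74]{CF74} R.~R.~Coifman and C.~Fefferman, \emph{Weighted norm inequalities for maximal functions and singular integrals}, Studia Math. \textbf{51} (1974), 241--250.

\bibitem[CT26]{CT26} M.~Cozzi and J.~Thompson, \emph{A half-space theorem for nonlocal minimal surfaces}, arXiv:2604.27628.

\bibitem[DDSV26]{DDSV26} L.~De~Gaspari, S.~Dipierro, O.~Savin, and E.~Valdinoci, \emph{Nonlocal approximation of stable minimal surfaces with prescribed number of connected components}, arXiv:2611.33476.

\bibitem[DT12]{DT12} C.~De~Lellis and P.~M.~Topping, \emph{Almost-Schur lemma}, Calc. Var. Partial Differential Equations \textbf{43} (2012), 347--354.

\bibitem[DSTV26]{DSTV26} S.~Dipierro, J.~Serra, R.~Tsiamis, and E.~Valdinoci, \emph{Stable $s$-minimal hypersurfaces in dimensions seven and eight}, arXiv:2611.17249.

\bibitem[FS84]{FS84} E.~B.~Fabes and D.~W.~Stroock, \emph{The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations}, Duke Math. J. \textbf{51} (1984), 997--1016.

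\bibitem[Flo24]{Flo24} E.~Florit-Simon, \emph{Weyl Law and convergence in the classical limit for min-max nonlocal minimal surfaces}, arXiv:2406.12162.

\bibitem[Giu03]{Giu03} E.~Giusti, \emph{Direct methods in the calculus of variations}, World Scientific, River Edge, NJ, 2003.

\bibitem[IMN18]{IMN18} K.~Irie, F.~C.~Marques, and A.~Neves, \emph{Density of minimal hypersurfaces for generic metrics}, Ann. of Math. (2) \textbf{187} (2018), 963--972.

\bibitem[MNS19]{MNS19} F.~C.~Marques, A.~Neves, and A.~Song, \emph{Equidistribution of minimal hypersurfaces for generic metrics}, Invent. Math. \textbf{216} (2019), 421--443.

\bibitem[MSW19]{MSW19} V.~Millot, Y.~Sire, and K.~Wang, \emph{Asymptotics for the fractional Allen--Cahn equation and stationary nonlocal minimal surfaces}, Arch. Ration. Mech. Anal. \textbf{231} (2019), 1129--1216.

\bibitem[Ser18]{Ser18} D.~Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire \textbf{35} (2018), 1209--1234.

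\bibitem[SZ21]{SZ21} A.~Song and X.~Zhou, \emph{Generic scarring for minimal hypersurfaces along stable hypersurfaces}, Geom. Funct. Anal. \textbf{31} (2021), 948--980.

\bibitem[WW26]{WW26} K.~Wang and Y.~Wang, \emph{Improvement of flatness for stationary nonlocal minimal surfaces}, arXiv:2612.16649.

\bibitem[WWW25]{WWW25} K.~Wang, J.~Wei, and K.~Wu, \emph{Quantitative stratification for the fractional Allen--Cahn equation and stationary nonlocal minimal surface}, arXiv:2503.16829.

\bibitem[Whi16]{Whi16} B.~White, \emph{Controlling area blow-up in minimal or bounded mean curvature varieties}, J. Differential Geom. \textbf{102} (2016), 501--535.

\end{thebibliography}

\end{document}
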